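\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\M{\mathcal{M}_g}
\def\C{\mathcal{C}_g}
\def\N{\mathcal{N}_g}
\def\Q{\mathcal{Q}}
\def\W{\mathcal{W}}
\def\Pr{\mathbb{P}}
\def\Thn{\Theta_{\mathrm{null}}}
\def\dv{\mathrm{div}\,}
\def\med{\mathrm{med}\,}
\def\eps{\varepsilon}

\begin{document}

\title{\LARGE\bf The Virasoro discrete series and divisors on covers of the moduli space of curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theta-null divisor on the moduli space of smooth even spin curves has class $\lambda/4$. We show that in large genus this is asymptotically the least positive multiple of $\lambda$ represented by an effective divisor on any finite \'etale cover of $\M$, among divisors whose equation satisfies a growth condition. More precisely, weights below $1/2$ of modular forms satisfying this condition can accumulate only at the numbers $\frac12-\frac3{m(m+1)}$, $m\geq3$. The reason is that Petersson products of the derivatives of such a form converge to the Shapovalov form of the Virasoro algebra. We verify the condition for theta-null and obtain in the limit the vacuum representation of central charge $1/2$.
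\end{abstract}

\section{Modular forms on the moduli space of curves.}

Let $\M$, $g\geq 3$, be the moduli orbifold of smooth complex curves, $\C\to\M$ the universal curve, $\lambda$ the Hodge line bundle and $\psi$ the relative cotangent bundle on $\C$. Over $\M$ the divisor of odd spinors with a multiple zero has class $(g+8)\lambda$, and the theta-null divisor $\Thn$ has class $\lambda/4$. These classes were found in~\cite{FV,Far}, and Basok~\cite{Bas} recovered them by writing down modular forms that cut out the divisors.

How small can a positive $w$ be if $w\lambda$ is the class of an effective divisor on some finite \'etale cover of $\M$? Divisibility gives no restriction: for $g\geq4$ the bundle $\lambda$ has roots of every order on suitable covers, by the results of Funar and Pitsch~\cite{FP}. We show that a restriction comes from representation theory.

{\bf Metrics.} Every curve carries its metric of curvature $-1$. This gives a metric on $\psi$ and a function $R$ on $\C$, the injectivity radius at the marked point. Let $\Delta$ be the Laplacian of the curve, $\Omega$ its period matrix and
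$$
Z(s)=\prod_{\gamma}\prod_{k\geq0}\bigl(1-e^{-(s+k)l_\gamma}\bigr)
$$
its Selberg zeta function, where $l_\gamma$ runs over the lengths of oriented primitive closed geodesics. We give $\lambda$ and the canonical bundle of $\M$ their Quillen metrics. That is, we divide the squared $L^2$-norms by $\det^*\Delta$ and by $Z(2)$ respectively. By the theorem of Zograf and Takhtajan~\cite{ZT} the curvature forms of these metrics are $\Theta_\lambda$ and $13\Theta_\lambda$, where
\begin{equation}\label{index}
\Theta_\lambda(\nu_1,\overline{\nu_2})=\frac1{12\pi}\int_C\nu_1\overline{\nu_2}\,dA
\end{equation}
for harmonic Beltrami differentials $\nu_1,\nu_2$ on a curve $C$. Let $\Pr$ be the Weil--Petersson probability measure on $\M$, and put $d\mu=Z(2)\,d\Pr\,dA$ on $\C$.

{\bf Unitary modular forms.} A {\it unitary modular form of weight $(w,h)\in\mathbb R^2$} is a non-zero holomorphic section $F$ of a Hermitian holomorphic vector bundle $E\to\C$ with scalar curvature form
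$$
\Theta_E=(w\,\Theta_\lambda+h\,\Theta_\psi)\cdot\mathrm{id}.
$$
The rank of $E$ is arbitrary. If $h=0$ and both $E$ and $F$ come from $\M$, we speak of a form of {\it weight $w$ on $\M$}.

An effective divisor $D$ of rational class $w\lambda$ on a finite \'etale cover of $\M$ defines such a form. Indeed, an isomorphism $\mathcal O(kD)\simeq\lambda^{kw}$ gives a metric on $\mathcal O(D)$. We take for $E$ the direct image of $\mathcal O(D)$, with the sheets orthogonal, and for $F=F_D$ the canonical section.

For a form of weight $w$ on $\M$ put
\begin{equation}\label{height}
u_F=\log\bigl(|F|^2Z(2)^{2w}\bigr),\qquad H(F)=\sup u_F-\med u_F\in[0,\infty],
\end{equation}
where $|\cdot|$ is the pointwise norm and $\med u=\sup\{t:\Pr(u\geq t)\geq1/2\}$. Thus $H(F)$ compares the largest value of $F$ with a typical one. It does not change when $F$ is multiplied by a constant, and $H(F^{\otimes k})=kH(F)$.

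{\bf The results.} Consider the set
$$
\W=\Bigl\{\frac12-\frac3{m(m+1)}\ :\ m\geq3\Bigr\}\cup\Bigl[\frac12,\infty\Bigr)
=\Bigl\{\frac14,\frac7{20},\frac25,\dots\Bigr\}\cup\Bigl[\frac12,\infty\Bigr).
$$
We prove that along any sequence of forms on $\M$ of weights $w>0$, with $g\to\infty$,
\begin{equation}\label{goal}
H(F)=o(w\,g\log g)\quad\Longrightarrow\quad \mathrm{dist}(w,\W)\to0
\end{equation}
(Theorem~\ref{weights}). Nothing is assumed about the degree or the monodromy of the cover. For theta-null we prove that $H=O(g)$, so the value $1/4$ is attained (Theorem~\ref{thetanull}). Behind~\eqref{goal} is a limit formula for the Petersson products of all derivatives of a form of any weight $(w,h)$ (Theorem~\ref{limit}).

We have not been able to remove the growth condition in~\eqref{goal}. What we show about a form whose weight stays away from $\W$ is that its supremum exceeds its median by a factor $g^{\eps wg}$. We do not show that such forms cannot exist.

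For Siegel modular forms the analogous restriction is the theorem of Resnikoff and Freitag that weights below $g/2$ are multiples of $1/2$ (see~\cite{Res,Fre}). The numbers $2w$ with $w\in\W$ are the positive central charges allowed by the theorem of Friedan, Qiu and Shenker~\cite{FQS}. Friedan and Shenker~\cite{FS} proposed to describe conformal field theories by sections of projectively flat Hermitian bundles on moduli spaces; see~\cite{CC} for modular forms constructed from vertex algebras. Here no field theory is given and no relation between different genera is assumed.

The action of the Virasoro algebra by Schiffer variations is due to Kontsevich~\cite{Kon}, Beilinson and Schechtman~\cite{BS}, and Arbarello, De Concini, Kac and Procesi~\cite{ADKP}. The idea of making such an action unitary by integration appears in the work of Airault and Malliavin~\cite{AM}, and a version with an indefinite form is constructed in~\cite{GQW}. The trace in Lemma~\ref{divergence} is the one behind the Ricci curvature of $\mathrm{Diff}(S^1)/S^1$, computed in~\cite{BR,KY}. Our contribution is that $\mu$ becomes a unitarizing measure in the limit $g\to\infty$.

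In Section~\ref{schiffer} we construct vector fields that satisfy the Witt relations up to errors vanishing as $R\to\infty$. In Section~\ref{virasoro} we lift them to operators on $E$. Section~\ref{series} contains the passage to the limit and the proof of~\eqref{goal}, and Section~\ref{theta} treats theta-null.

\section{Schiffer variations on the space of Fuchsian groups.}\label{schiffer}

Let $\N$ be the set of torsion-free cocompact Fuchsian groups $\Gamma$ of genus $g$ acting on the unit disc $\mathbb D$. We do not identify conjugate groups. Sending $\Gamma$ to the curve $\mathbb D/\Gamma$ with the point $0$ and the direction $\partial_z$ identifies $\N$ with the circle bundle of the relative tangent bundle of $\C$.

Let $\Q_g$ be the complex manifold of quasi-Fuchsian groups of genus $g$ for which $0$ and $\infty$ lie in different components of the domain of discontinuity. Then $\N$ is a totally real submanifold of $\Q_g$ of maximal dimension. Holomorphic vector fields on $\Q_g$ therefore restrict to complex vector fields on $\N$, and restriction preserves brackets.

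{\bf The vector fields.} We say that a vector field $\Xi$ on the domain of discontinuity of $\Gamma\in\Q_g$ {\it represents} a tangent vector $X\in T_\Gamma\Q_g$ if
$$
X(\gamma)(z)=\Xi(\gamma z)-\gamma'(z)\,\Xi(z)\qquad\text{for all }\gamma\in\Gamma .
$$
If $\Xi$ is holomorphic, then $X$ deforms both quotient curves trivially. By Bers' theorem~\cite{Bers} it is then an infinitesimal conjugation by a M\"obius field. The difference of $\Xi$ and this field is invariant and holomorphic, so it vanishes. Thus {\it a holomorphic representing field is a M\"obius field}.

Put $\xi_n=z^{n+1}\partial_z$. For $n\neq0$ let $e_n=0$ if $n<0$ and $e_n=\infty$ if $n>0$. Let $\Pi_n$ subtract from a field holomorphic near $0$ and $\infty$ the M\"obius field that makes it vanish at $e_n$ and vanish to second order at $e_{-n}$. Define
\begin{equation}\label{Xi}
\Xi_n=\xi_n+\eta_n,\qquad \eta_n=\sum_{\gamma\in\Gamma\smallsetminus\{1\}}\Pi_n\gamma^*\xi_n ,
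\end{equation}
and put $\Xi_0=\xi_0$, $\eta_0=0$.

To see that the series converges, choose $\rho<1$ so that all translates of the discs $B_0=\{|z|<\rho\}$ and $B_\infty=\{|z|>1/\rho\}$ are disjoint. Multiply $\xi_n$ by a cutoff function to get a smooth field $\tilde\xi$ that vanishes near $e_n$ and equals $\xi_n$ outside $B_{e_n}$. Put $\nu=\overline\partial\tilde\xi$. The Beltrami differentials $\gamma^*\nu$ have disjoint supports. For $n>0$ and $z$ outside the non-trivial translates of $B_\infty$, the Cauchy formula gives
\begin{equation}\label{cauchy}
\eta_n(z)=-\frac1\pi\int_{\mathbb C}\ \sum_{\gamma\neq1}(\gamma^*\nu)(\zeta)\,\frac{z^2}{\zeta^2(\zeta-z)}\,d^2\zeta .
\end{equation}
For $n<0$ the kernel is $z/(\zeta(\zeta-z))$. Inside a translate only one term of the series changes. So~\eqref{Xi} converges, locally uniformly in $\Gamma$, to a meromorphic field with poles only on the orbit of $e_n$.

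The field $\tilde\Xi=\sum_\gamma\Pi_n\gamma^*\tilde\xi$ solves $\overline\partial\tilde\Xi=\nu_\Gamma$, where $\nu_\Gamma=\sum_\gamma\gamma^*\nu$ is bounded and invariant. Hence $\tilde\Xi$ represents a tangent vector. Since $\Xi_n-\tilde\Xi$ is invariant, $\Xi_n$ represents the same vector. We obtain holomorphic vector fields $X_n$ on $\Q_g$ represented by $\Xi_n$, for all $n\in\mathbb Z$.

The Chern connection of $\psi$ splits the complexified tangent bundle of $\N$ as
$$
T^{1,0}\oplus\mathbb CX_0\oplus T^{0,1},
$$
where $T^{1,0}$ and $T^{0,1}$ are the horizontal lifts of the corresponding bundles on $\C$. For $n>0$ the field $\Xi_n$ is holomorphic in $\mathbb D$ and is $O(z^2)$ at the origin. So $X_n$ kills every holomorphic function of the curve, the point and the tangent vector, which means that $X_n\in T^{0,1}$. Reflection in the unit circle gives
$$
\overline{X_n}=-X_{-n}.
$$
Thus $X_{-n}\in T^{1,0}$. A cotangent vector to $\C$ at $(C,p)$ is an element $q\in H^0(C,\omega_C^{2}(p))$, and Stokes' formula gives
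\begin{equation}\label{pairing}
q(X_{-n})=\pi\,\mathrm{Res}_0\,(q\,\xi_{-n}).
\end{equation}
Hence the vectors $X_{-n}$, $n>0$, span $T^{1,0}$. By the Riemann--Roch theorem the first $2g-2$ of them are independent.

{\bf Small functions.} For $K,r\geq1$ let $\Q(K,r)\subset\bigsqcup_g\Q_g$ be the set of groups $f\Gamma f^{-1}$ of the following form. The group $\Gamma$ lies in some $\N$ and has $R(\Gamma)\geq r$. The map $f$ is a $K$-quasiconformal homeomorphism of the sphere with $\Gamma$-invariant Beltrami coefficient, it fixes $0$ and $\infty$, and $K^{-1}\leq|f(1)|\leq K$.

We call a holomorphic function $a$ on $\bigsqcup_g\Q_g$ {\it small} if for every $K$ the quantity $\sup_{\Q(K,r)}|a|$ is finite for $r=1$ and tends to zero as $r\to\infty$. These bounds are uniform in the genus. The sign $\approx$ denotes equality up to a small function.

\begin{lemma}\label{small}
1) The Taylor coefficients of $\eta_n$ at $0$ and at $\infty$ are small. So is the function
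$$
\sigma(\Gamma)=\sum_{\gamma\neq1}\gamma'(0)\,(\gamma^{-1})'(0).
$$

2) If $a$ is small, then $X_na$ is small for every $n$.
\end{lemma}

\begin{proof}
1) For fixed $K$ the maps $f$ lie in a compact family. So there is $\rho=\rho(K)$ such that $B_0$ lies in the image under $f$ of the hyperbolic disc of radius $1$ about $0$, and likewise at $\infty$. This $\rho$ works for all groups in $\Q(K,1)$, and $\|\nu\|_\infty$ is bounded in terms of $K$ and $n$.

For a group in $\Q(K,r)$ the non-trivial translates of $B_0$ and $B_\infty$ lie in $\{\rho\leq|z|\leq1/\rho\}$. They also lie in $f(A_r)$, where $A_r$ is the complement of the hyperbolic discs of radius $2r-1$ about $0$ and $\infty$. The area of $A_r$ tends to zero. By the area distortion theorem~\cite{GR}, so does the area of $f(A_r)$, uniformly in $f$. The claim about $\eta_n$ now follows from~\eqref{cauchy}. The claim about $\sigma$ follows from the inequalities
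$$
|\sigma|\leq\sum_{\gamma\neq1}|\gamma'(0)|^2\leq\frac1{\pi\rho^2}\sum_{\gamma\neq1}\mathrm{area}(\gamma B_0).
$$

2) Let $\Gamma\in\Q(K,r)$ and $n\neq0$. Let $f_t$ be the quasiconformal map with Beltrami coefficient $t\nu_\Gamma$ that fixes $0$ and $\infty$ and sends $1$ to $\exp(t\,\tilde\Xi(1))$. For $n=0$ take $f_t(z)=e^tz$. The family $f_t\Gamma f_t^{-1}$ is holomorphic in $t$ and has derivative $X_n$ at $t=0$. There are $\tau>0$ and $K'$, depending only on $K$ and $n$, such that it stays in $\Q(K',r)$ for $|t|\leq\tau$. The Cauchy inequality gives
\begin{equation}\label{disc}
\sup_{\Q(K,r)}|X_na|\leq\tau^{-1}\sup_{\Q(K',r)}|a| .
\end{equation}
\end{proof}

\begin{prop}\label{witt}
For all $m,n\in\mathbb Z$ there are small functions $a_{mn}^k$, of which only finitely many are non-zero, such that
\begin{equation}\label{bracket}
[X_m,X_n]=(n-m)X_{m+n}+\sum_k a^k_{mn}X_k .
\end{equation}
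Moreover, $[X_0,X_n]=nX_n$. For $m,n>0$ the bracket $[X_m,X_n]$ involves only $X_k$ with $k>0$, and $[X_m,X_{-n}]$ involves only $X_k$ with $-n\leq k\leq m$.
\end{prop}

\begin{proof}
Let $\Xi$ be a meromorphic representing field with poles only on the orbits of $0$ and $\infty$. Let $\sum a_k\xi_k$ and $\sum b_k\xi_k$ be its Laurent expansions at $0$ and $\infty$. Then
\begin{equation}\label{expand}
\Xi=\sum_{k<0}a_k\Xi_k+\sum_{k>0}b_k\Xi_k+\Bigl(a_0-\sum_{k<0}a_k\,\eta_k'(0)\Bigr)\,\xi_0 .
\end{equation}
Indeed, the difference of the two sides has no poles, so it is a M\"obius field. It vanishes at $\infty$ and to second order at $0$, so it is zero.

The field $X_n+\Xi_n$ on the space of pairs $(\Gamma,z)$ is invariant under $(\Gamma,z)\mapsto(\Gamma,\gamma z)$, and so are brackets of such fields. Therefore $[X_m,X_n]$ is represented by
$$
(n-m)\,\xi_{m+n}+[\xi_m,\eta_n]+[\eta_m,\xi_n]+[\eta_m,\eta_n]+X_m\eta_n-X_n\eta_m .
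$$
By Lemma~\ref{small} the Laurent coefficients of all terms but the first are small. Now~\eqref{expand} gives~\eqref{bracket}. The remaining claims follow from~\eqref{expand} and the orders of vanishing of $\eta_m$ and $\eta_n$ at $0$ and $\infty$.
\end{proof}

\section{Asymptotic Virasoro relations.}\label{virasoro}

Lift $\mu$ to $\N$ using the invariant probability measure on the circles, and take all divergences with respect to this lift. In this section the indices are fixed and $g$ is large compared with them.

{\bf Curvature forms.} Let $V\in T^{1,0}$ and $W\in T^{0,1}$. The vertical part of their bracket is given by the curvature of the circle bundle:
\begin{equation}\label{vertical}
[W,V]=[W,V]^{1,0}+\Theta_\psi(V,W)\,X_0+[W,V]^{0,1}.
\end{equation}
To check the sign, note that $[X_1,X_{-1}]=-2X_0$ and that along the fiber of $\C$ we have $\Theta_\psi=2\,dz\wedge d\overline z$ at the origin.

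\begin{lemma}\label{curvature}
For $m,n>0$ we have
$$
\Theta_\psi(X_{-n},X_m)\approx-2n\,\delta_{mn},\qquad
\Theta_\lambda(X_{-n},X_m)\approx-\frac{n^3-n}6\,\delta_{mn}.
$$
\end{lemma}

\begin{proof}
The first formula follows from~\eqref{vertical} and~\eqref{bracket}. The second is trivial if $m=1$ or $n=1$, because $X_{\pm1}$ do not move the curve. Let $m,n\geq2$. Holomorphic quadratic differentials on $\mathbb D/\Gamma$, with the norm dual to the Weil--Petersson norm, have the reproducing kernel
$$
\frac{12}\pi\sum_{\gamma}\frac{\gamma'(z)^2}{(1-\gamma(z)\overline\zeta)^4}
=\frac2\pi\sum_{m\geq2}(m^3-m)\,\overline\zeta^{\,m-2}\sum_\gamma\gamma(z)^{m-2}\gamma'(z)^2
=\frac2\pi\sum_{m\geq2}\Xi_m'''(z)\,\overline\zeta^{\,m-2}.
$$
By~\eqref{pairing} the Weil--Petersson product of the images of $X_{-n}$ and $X_{-m}$ is $2\pi$ times the coefficient of $z^{n-2}$ in $\Xi_m'''$. Up to a small function this is $2\pi(n^3-n)\delta_{mn}$. It remains to use~\eqref{index} and $X_m=-\overline{X_{-m}}$.
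\end{proof}

{\bf The divergence.} We will not need the functions $\dv X_n$ themselves, only the following relation between them.

\begin{lemma}\label{divergence}
For $m,n>0$ we have $X_m(\dv X_{-n})\approx\dv[X_m,X_{-n}]^{1,0}$.
\end{lemma}

\begin{proof}
Put $V=X_{-n}$ and $W=X_m$. Take local holomorphic coordinates on $\C$, and let $D_a$, $D_{\overline b}$ be the horizontal lifts of the coordinate fields. Write $V=V^aD_a$ and $W=W^{\overline b}D_{\overline b}$. If $e^\varphi$ is the density of $\mu$ in these coordinates, then $\partial\overline\partial\varphi=13\Theta_\lambda+\Theta_\psi$ and
$$
\dv V=D_aV^a+V^a\varphi_a,\qquad [W,V]^{1,0}=(WV^a)D_a,\qquad
[D_{\overline b},D_a]=\Theta_\psi(D_a,D_{\overline b})\,X_0 .
$$
It follows that
\begin{equation}\label{three}
W(\dv V)-\dv[W,V]^{1,0}
=(13\Theta_\lambda+\Theta_\psi)(V,W)+\Theta_\psi([X_0,V],W)-(D_aW^{\overline b})(D_{\overline b}V^a).
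\end{equation}
Since $[X_0,V]=-nV$, Lemma~\ref{curvature} shows that up to a small function the first two terms add up to
\begin{equation}\label{firsttwo}
\Bigl(-\frac{13}6(n^3-n)-2n+2n^2\Bigr)\delta_{mn}=-\frac{13n^3-12n^2-n}{6}\,\delta_{mn}.
\end{equation}

The product $(D_aW^{\overline b})(D_{\overline b}V^a)$ is the trace of $AB$, where $A:T^{0,1}\to T^{1,0}$ and $B:T^{1,0}\to T^{0,1}$ are the bundle maps
$$
A(U)=[U,V]^{1,0},\qquad B(U)=[U,W]^{0,1}.
$$
The fields $X_j$ with $j>0$ span $T^{0,1}$. So by Proposition~\ref{witt} the image of $A$ lies in the span of the independent vectors $X_{-1},\dots,X_{-n}$, and the trace can be computed on this $n$-dimensional space. Up to finitely many terms with small coefficients,
$$
B(X_{-k})=(m+k)X_{m-k}\quad(0<k<m),\qquad A(X_j)=-(n+j)X_{j-n}\quad(0<j<n),
$$
and the leading terms vanish for $k\geq m$ and for $j\geq n$. Hence
$$
-\mathrm{tr}\,AB\approx\delta_{mn}\sum_{k=1}^{n-1}(n+k)(2n-k)=\frac{13n^3-12n^2-n}{6}\,\delta_{mn},
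$$
which cancels~\eqref{firsttwo}.
\end{proof}

{\bf The operators.} Let $E$ be the bundle of a form $F$ of weight $(w,h)$. Pull it back to $\N$ together with its Chern connection $\nabla$. For $n>0$ put
$$
L_n=-\nabla_{X_n},\qquad L_0=h-\nabla_{X_0},\qquad L_{-n}=-\nabla_{X_{-n}}-\dv X_{-n}.
$$
Denote by $\langle\,,\rangle$ and $\|\cdot\|$ the scalar product and the norm in $L^2(\N,E,\mu)$. Since $\overline{X_n}=-X_{-n}$ and $\dv X_0=0$, on compactly supported smooth sections we have
\begin{equation}\label{adjoint}
L_n^*=L_{-n}\qquad(n\in\mathbb Z).
\end{equation}
Since $F$ is a holomorphic section on $\C$,
\begin{equation}\label{highest}
L_nF=0\quad(n>0),\qquad L_0F=hF .
\end{equation}

\begin{prop}\label{relations}
For all $m,n\in\mathbb Z$,
\begin{equation}\label{vir}
[L_m,L_n]=(m-n)L_{m+n}+\frac{2w}{12}\,(m^3-m)\,\delta_{m+n,0}+\sum_ka_kL_k+a+wa'+ha'',
\end{equation}
where the sum is finite and $a_k,a,a',a''$ are small functions depending only on $m$ and $n$.
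\end{prop}

\begin{proof}
The form $\Theta_E$ is horizontal and of type $(1,1)$. So for $m,n\geq0$ we have $[L_m,L_n]=\nabla_{[X_m,X_n]}$, and Proposition~\ref{witt} applies. For $m,n\leq0$ the commutator is $\nabla_{[X_m,X_n]}+\dv[X_m,X_n]$. Here we also use that $\dv(aX_k)=a\,\dv X_k+X_ka$, where $X_ka$ is small whenever $a$ is.

Finally, for $m,n>0$,
$$
[L_m,L_{-n}]=\nabla_{[X_m,X_{-n}]}+X_m(\dv X_{-n})-\Theta_E(X_{-n},X_m).
$$
By Proposition~\ref{witt} and Lemma~\ref{divergence}, the first two terms give $(m+n)L_{m-n}-2nh\,\delta_{mn}$, up to errors of the stated kind. By Lemma~\ref{curvature} the last term gives $\bigl(w(n^3-n)/6+2nh\bigr)\delta_{mn}$.
\end{proof}

\section{The discrete series of weights.}\label{series}

\subsection{Estimates for derivatives.}

A {\it word} of length $k$ is a product $P=L_{n_1}\cdots L_{n_k}$. For a smooth function $\chi$ on $\N$ with compact support in $\{R\geq1\}$ put
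$$
[\chi]_s=\sum_{k=0}^s\ \sum_{|i_1|,\dots,|i_k|\leq s}\|(X_{i_1}\cdots X_{i_k}\chi)\,F\| .
$$

\begin{lemma}\label{apriori}
For every word $P$ there are numbers $s$ and $M$, depending only on $P$ and on a bound for $|w|+|h|$, such that
$$
\|\chi\,PF\|\leq M\,[\chi]_s
$$
for all large $g$ and all $F$ and $\chi$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the algebra of sums of a constant and a small function. It is stable under all $X_n$, and its elements are bounded on $\{R\geq1\}$. Hence $[a\chi]_s\leq\mathrm{const}\cdot[\chi]_s$ for $a\in\mathcal A$.

We use induction on the length of $P$. Suppose that $P$ contains a letter $L_n$ with $n\geq0$. Move it to the right by~\eqref{vir} and apply~\eqref{highest}. This writes $PF$ as a combination of shorter words applied to $F$, with coefficients in $\mathcal A$, and the estimate follows.

Otherwise $P=L_{-n}P'$ with $n>0$. Put $v=\chi P'F$. The sections $\chi PF$ and $L_{-n}v$ differ by $(X_{-n}\chi)P'F$, so it is enough to estimate $L_{-n}v$. We have already estimated $\|v\|$ and $\|L_jv\|$ for every $j\geq0$. By~\eqref{adjoint},
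$$
\|L_{-n}v\|^2=\|L_nv\|^2+\langle[L_n,L_{-n}]v,v\rangle .
$$
Substitute~\eqref{vir}. The only terms that remain to be estimated are $\langle aL_{-j}v,v\rangle=\langle v,L_j(\overline av)\rangle$ with $j>0$ and $a\in\mathcal A$. They are at most $\mathrm{const}\cdot\|v\|\,(\|v\|+\|L_jv\|)$.
\end{proof}

{\bf Cutoff functions.} Fix a smooth function $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. On $\N$ the function $\sigma$ of Lemma~\ref{small} satisfies
$$
\sigma=\sum_{\gamma\neq1}\cosh^{-4}\bigl(\tfrac12\,\mathrm{dist}(0,\gamma0)\bigr)\geq\cosh^{-4}R .
$$
So $\beta(10\sigma)$ is supported in $\{R\geq1\}$. Since $\sigma$ is small, $\beta(10\sigma)=1$ on $\{R\geq r_0\}$ for an absolute constant $r_0$. Every iterated derivative of $\beta(10\sigma)$ along the fields $X_n$ is bounded uniformly in $g$.

To obtain compact support we use the function
$$
\Psi=\sum_\gamma\beta(l_\gamma)\log(1/l_\gamma),
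$$
where the sum is over unoriented primitive closed geodesics. It has at most $3g-3$ non-zero terms, and it is proper by Mumford's compactness theorem. Each $l_\gamma$ extends to marked quasi-Fuchsian groups as a holomorphic function with positive real part. The Schwarz lemma on the discs from the proof of Lemma~\ref{small} shows that $X_n\log l_\gamma$ is bounded over $\Q(K,1)$, uniformly in $\gamma$. By~\eqref{disc} the same holds for its derivatives. So for fixed $g$ every iterated derivative of $\Psi$ of positive order is bounded on $\{R\geq1\}$.

\subsection{The limit of Petersson products.}

Let $F_j$ be unitary modular forms of genera $g_j\to\infty$ and weights $(w_j,h_j)\to(w,h)$. We call the sequence {\it spread} if $\|F_j\|=1$ and
\begin{equation}\label{spread}
\int_{\{R<r\}}|F_j|^2\,d\mu\to0\qquad\text{for every }r>0 .
\end{equation}
For a spread sequence put
$$
v_j=\chi_jF_j,\qquad\chi_j=\beta(10\sigma)\,\beta(\Psi/T_j).
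$$
Here $T_j$ is chosen so large that two conditions hold. The integral of $|F_j|^2$ over $\{\Psi>T_j/2\}$ is less than $1/j$. All derivatives of $\beta(\Psi/T_j)$ of orders $1,\dots,j$ along $X_{-j},\dots,X_j$ are less than $1/j$ in absolute value on $\{R\geq1\}$. Note that $\|v_j-F_j\|\to0$.

Recall that the Verma module of the Virasoro algebra with central charge $c$ and weight $h$ is generated by a vector $\mathbf v$ with $L_n\mathbf v=0$ for $n>0$ and $L_0\mathbf v=h\mathbf v$. Its {\it Shapovalov form} $(\,,)_{c,h}$ is the unique Hermitian form with $(\mathbf v,\mathbf v)_{c,h}=1$ and $L_n^*=L_{-n}$. By the theorem of Friedan, Qiu and Shenker~\cite{FQS}, if this form is positive semidefinite, then either $c\geq1$ and $h\geq0$, or
\begin{equation}\label{fqs}
c=1-\frac6{m(m+1)},\qquad h=\frac{((m+1)p-mq)^2-1}{4m(m+1)}
\end{equation}
for some integers $m\geq2$ and $1\leq q\leq p\leq m-1$.

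\begin{thm}\label{limit}
For a spread sequence of unitary modular forms and any words $P$, $P'$ we have
\begin{equation}\label{gram}
\lim_{j\to\infty}\langle Pv_j,P'v_j\rangle=(P\mathbf v,P'\mathbf v)_{2w,h}.
\end{equation}
In particular, either $w\geq1/2$ and $h\geq0$, or $(2w,h)$ is one of the pairs~\eqref{fqs}.
\end{thm}

\begin{proof}
Fix $s$. By~\eqref{spread} and the choice of $T_j$, the numbers $[\chi_j]_s$ are bounded and $[X_n\chi_j]_s\to0$ for every $n$. If $a$ is small, then $a$ and its derivatives are bounded on $\{R\geq1\}$ and tend to zero as $R\to\infty$. So~\eqref{spread} also gives $[a\chi_j]_s\to0$.

By the Leibniz rule and Lemma~\ref{apriori}, the norms $\|Pv_j\|$ are bounded. For the same reason, together with~\eqref{highest},
\begin{equation}\label{errors}
\|P\,a\,P'v_j\|\to0,\qquad\|PL_nv_j\|\to0,\qquad\|P(L_0-h)v_j\|\to0
\end{equation}
for all words $P$, $P'$, all small $a$ and all $n>0$.

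By~\eqref{adjoint} it is enough to prove~\eqref{gram} when $P'$ is the empty word. Using~\eqref{vir}, reorder the letters of $P$ so that the indices increase from left to right. By~\eqref{errors} the terms containing a small function do not contribute to the limit. An ordered word that contains a letter with positive index contributes nothing, again by~\eqref{errors}. The same holds for a negative index, after the first letter is moved to the other side of the scalar product. Finally, $L_0^k$ contributes $h^k$. These are the rules that compute $(P\mathbf v,\mathbf v)_{2w,h}$, which proves~\eqref{gram}.

Thus the Shapovalov form is a limit of positive semidefinite forms, and the theorem of Friedan, Qiu and Shenker applies.
\end{proof}

\subsection{Curves with many short loops.}

To apply Theorem~\ref{limit} we show that curves on which $R$ is often bounded are superexponentially rare. For $r,\alpha>0$ let $\mathcal B(r,\alpha)\subset\M$ be the set of curves on which $\{R<r\}$ has area at least $\alpha g$.

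\begin{prop}\label{rare}
There is $\kappa=\kappa(r,\alpha)>0$ such that $\Pr(\mathcal B(r,\alpha))\leq g^{-\kappa g}$ for all large $g$.
\end{prop}

\begin{proof}
On a curve from $\mathcal B(r,\alpha)$ take a maximal family of disjoint simple closed geodesics of length at most $2r$. A point with $R<r$ lies on an essential simple loop of length less than $2r$. By maximality, this loop meets a member of the family or is homotopic to one. Let $l$ be the length of that member.

In the first case the point is within distance $r$ of the geodesic. Such points fill an area at most $4r\sinh r$. In the second case its distance $d$ from the geodesic satisfies $\sinh(l/2)\cosh d\leq\sinh r$. Such points fill an area at most $4\sinh r$. So the family has at least $k$ members, where $k=\lceil\alpha g/((4r+4)\sinh r)\rceil$. We may assume that $k\leq3g-3$.

We bound the expected number of $k$-element families. Let $V_{g,n}(l_1,\dots,l_n)$ be the Weil--Petersson volumes. We use the estimates
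$$
V_{g,n}(l_1,\dots,l_n)\leq e^{\sum l_i/2+O(2g-2+n)}\,(2g-2+n)!\,,\qquad V_{g,0}\geq e^{-O(g)}(2g)!\,,
$$
which follow from~\cite{Gru,ST} and~\cite[Lemma 3.2]{Mir}.

The topological type of a family is a stable graph with $k$ edges. Let it have $q$ vertices, of genera $g_i$ and valences $n_i$. If each graph is weighted by the inverse order of its automorphism group, Mirzakhani's integration formula (see~\cite{Mir}) bounds the expectation by
$$
\frac{e^{O(g)}}{(2g)!}\sum_{q}\ \sum_{(g_i,n_i)_{i=1}^q}\frac{(2k-1)!!}{q!}\prod_{i=1}^q\frac{(2g_i-2+n_i)!}{n_i!},
$$
with implied constant depending on $r$. The sum has $e^{O(g)}$ terms. Let $q_0$ be the number of vertices of genus zero. Then $3q_0\leq2k$, and the numbers $2g_i-2$ at the other vertices add up to $2g-2-2k+2q_0$. So each term is at most
$$
e^{O(g)}\,\frac{k!}{q_0!}\,(2g-2-2k+2q_0)!\ \leq\ e^{O(g)}g^{2g-k+q_0}\ \leq\ e^{O(g)}g^{2g-k/3}.
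$$
Hence $\Pr(\mathcal B(r,\alpha))\leq e^{O(g)}g^{-k/3}$.
\end{proof}

We also need a lower bound for $Z(2)$. By~\cite[Theorem 4.2]{Mir}, for a suitable $l_0>0$ the systole is at least $l_0$ with probability at least $3/4$. Such a curve has $O(ge^l)$ closed geodesics of length at most $l$ (see~\cite[Lemma 6.6.4]{Bus}). Therefore
\begin{equation}\label{zeta}
Z(2)<1\ \text{ everywhere},\qquad Z(2)\geq e^{-O(g)}\ \text{ with probability at least }3/4 .
\end{equation}

\subsection{The weights.}

\begin{thm}\label{weights}
For every $\delta>0$ there are $\eps>0$ and $g_0$ with the following property. If $g\geq g_0$ and $F$ is a unitary modular form of weight $w>0$ on $\M$ with
$$
H(F)\leq\eps\,w\,g\log g,
$$
then $\mathrm{dist}(w,\W)<\delta$. In particular, $w>1/4-\delta$.
\end{thm}

\begin{proof}
Otherwise there is a sequence of forms with $g\to\infty$, $H(F)=o(wg\log g)$ and $\mathrm{dist}(w,\W)\geq\delta$. We may assume that the weights converge. If their limit is zero, replace each $F$ by $F^{\otimes k}$ with $k=\lfloor1/(8w)\rfloor$. This does not change $H(F)/w$. In either case we obtain a sequence with $w<1/2$ and $H(F)=o(g\log g)$ whose weights converge to a positive number outside $\W$.

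The image of the measure $|F|^2d\mu$ on $\M$ is proportional to $e^{u_F}Z(2)^{1-2w}\,d\Pr$. By~\eqref{zeta} this density is at most $\exp(\sup u_F)$ everywhere. It is at least $\exp(\med u_F-O(g))$ with probability at least $1/4$. So we can normalize $F$ by $\|F\|=1$, and the density then becomes at most $e^{H(F)+O(g)}=g^{o(g)}$. Proposition~\ref{rare} gives
$$
\int_{\{R<r\}}|F|^2\,d\mu\leq\frac{\alpha g}{4\pi(g-1)}+g^{o(g)}g^{-\kappa(r,\alpha)g}
$$
for all $r,\alpha>0$ and large $g$. So the sequence is spread. By Theorem~\ref{limit} the limit of the weights lies in $\W\cup\{0\}$, a contradiction.
\end{proof}

\section{Minimality of the theta-null divisor.}\label{theta}

For a theta characteristic $\eta$ put $\vartheta_\eta=\theta[\eta](0,\Omega)$. On the moduli space of smooth even spin curves $\vartheta_\eta^8$ is a section of $\lambda^4$ with divisor $16\,\Thn$ (see~\cite[Section 5]{Bas}). Put $Y=\mathrm{Im}\,\Omega$. The form $F=F_{\Thn}$ has weight $1/4$, and up to a constant factor
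\begin{equation}\label{norm}
|F|^2=\sum_\eta N_\eta^{1/2},\qquad N_\eta=|\vartheta_\eta|^2\Bigl(\frac{\det Y}{\det^*\Delta}\Bigr)^{1/2}.
\end{equation}

{\bf Determinants of Laplacians.} Let $\Delta_\eta$ be the square of the Dirac operator acting on sections of $\eta$. The bosonization formula, with the constants given in~\cite[Section 1]{Wen}, says that
\begin{equation}\label{boson}
N_\eta=e^{O(g)}\det\Delta_\eta ,
\end{equation}
where the factor depends only on $g$ and both sides vanish when $\eta$ is effective. In~\cite{Wen} the formula is stated for the Arakelov metric. It holds for the hyperbolic metric as well, because $\det\Delta_\eta\cdot(\det^*\Delta/\mathrm{area})^{1/2}$ is conformally invariant by Polyakov's formula.

For $s>1$ the Selberg trace formula gives (see~\cite{Sar})
\begin{equation}\label{selberg}
\det\bigl(\Delta+s(s-1)\bigr)=\phi_0(s)^{g-1}Z(s),\qquad
\det\bigl(\Delta_\eta+(s-\tfrac12)^2\bigr)=\phi_1(s)^{g-1}Z_\eta(s).
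\end{equation}
Here $\phi_0$ and $\phi_1$ are universal smooth positive functions and
$$
\log Z_\eta(s)=-\sum_\gamma\sum_{k\geq1}\frac{\eps_\gamma^k}{k}\,\frac{e^{-skl_\gamma}}{1-e^{-kl_\gamma}},
$$
with signs $\eps_\gamma=\pm1$ determined by $\eta$. The same series with all signs positive is $\log Z(s)$.

\begin{prop}\label{bound}
We have $H(F_{\Thn})=O(g)$.
\end{prop}

\begin{proof}
The function $f(t)=\log\det(\Delta_\eta+t)$ is concave, since $f''(t)=-\mathrm{tr}\,(\Delta_\eta+t)^{-2}$. Hence $f(0)\leq f(9)-9f'(9)$. By~\eqref{selberg} at $s=7/2$ and the inequality $1+x\leq e^x$,
$$
\log\det\Delta_\eta\leq O(g)+\sum_\gamma\sum_{k\geq1}\frac{1+\frac32kl_\gamma}{k}\,\frac{e^{-7kl_\gamma/2}}{1-e^{-kl_\gamma}}\leq O(g)-\log Z(2).
$$
Together with~\eqref{norm} and~\eqref{boson} this gives $|F|^2Z(2)^{1/2}\leq e^{O(g)}$. Thus $\sup u_F\leq O(g)$.

Apply the same argument to the concave function $\log(t^{-1}\det(\Delta+t))$ at $s=2$. Since $Z(2)<1$ and $Z'(2)>0$, we get $\det^*\Delta\leq e^{O(g)}$. Next, summing the theta series over all characteristics gives
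$$
\sum_\eta|\vartheta_\eta|^2=2^g\sum_{b\in\mathbb Z^g}e^{-2\pi\,b^TYb}\sum_{a\in\frac12\mathbb Z^g}e^{-2\pi\,a^TYa+4\pi i\,a^T(\mathrm{Re}\,\Omega)b}.
$$
By the Poisson formula every inner sum is positive, and the one with $b=0$ is at least $2^g(\det2Y)^{-1/2}$. Therefore $|F|^4\geq\sum_\eta N_\eta\geq e^{-O(g)}$ on all of $\M$. Now~\eqref{zeta} gives $\med u_F\geq-O(g)$.
\end{proof}

\begin{thm}\label{thetanull}
Let $A_g\to\infty$ and $A_g=o(\log g)$. Let $w_g$ be the infimum of the numbers $w>0$ for which some finite \'etale cover of $\M$ carries an effective divisor $D$ of class $w\lambda$ with $H(F_D)\leq A_g\,wg$. Then
$$
\lim_{g\to\infty}w_g=\frac14 .
$$
Moreover, the normalized forms $F_{\Thn}$ are spread. The Petersson products~\eqref{gram} of their derivatives converge to the scalar products in the vacuum representation of the Virasoro algebra with central charge $1/2$.
\end{thm}

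\begin{proof}
By Proposition~\ref{bound} the divisor $\Thn$ satisfies the growth condition for large $g$, so $w_g\leq1/4$. Theorem~\ref{weights} gives $\liminf w_g\geq1/4$. The proof of Theorem~\ref{weights} shows that forms of weight $1/4$ with $H=O(g)$ are spread, so Theorem~\ref{limit} applies with $(2w,h)=(1/2,0)$.
\end{proof}

\begin{rem}
For $w=1/4$ Theorem~\ref{limit} allows only $h=0$, $1/16$ and $1/2$. The first value belongs to theta-null. The last is the weight of the odd spinor $\sqrt{\varsigma}$ used in~\cite{Bas} to compute the class of the divisor of spinors with a multiple zero. We do not know whether any of the weights $7/20,\ 2/5,\dots$ occurs on a finite cover of $\M$.
\end{rem}

\end{document}
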